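\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Restrictions of solutions of fully nonlinear equations]
{On the restrictions to subspaces of solutions of fully nonlinear
elliptic equations with no convexity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^{1,\alpha}$ function on a cube in $\bR^{n}$
is the restriction of a viscosity solution of a smooth uniformly
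elliptic equation $F(D^{2}u)=0$ in $n+m$ variables. The number $m$
depends only on $\alpha$. The ellipticity constant and the smooth
boundary data do not depend on the function, once its norm is
bounded by one. Thus the classical $C^{1,\alpha}$ estimate is the
only constraint that uniform ellipticity imposes along subspaces of
large codimension. In codimension of order $\sqrt{n}$ the whole
gradient can be prescribed as well. We also show that these results
fail for hyperplanes, and that no single operator serves all functions.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about viscosity solutions of the equation
\begin{equation}\label{eq}
F(D^{2}u)=0
\end{equation}
in domains of $\bR^{d}$. Here $F$ is a function on the space $\bS$
of symmetric $d\times d$ matrices, which carries the norm
$|X|=(\tr X^{2})^{1/2}$. For $\delta\in(0,1]$ let $\bS_{\delta}$
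consist of the matrices with eigenvalues in $[\delta,\delta^{-1}]$.
We call $F$ \emph{$\delta$-elliptic} if it is Lipschitz continuous
and $DF\in\bS_{\delta}$ almost everywhere, and \emph{uniformly
elliptic} if this holds for some $\delta$. No convexity of $F$ is
assumed.

Solutions of such equations are locally in $C^{1,\gamma}$ with
$\gamma=\gamma(d,\delta)>0$ (see \cite[Corollary 5.7]{CC}). We show
that, along subspaces of large codimension, nothing more can be said.
For instance, let $g$ be a primitive of a Weierstrass function of
exponent $1/2$, or any other $C^{1,1/2}$ function of any number $n$
of variables. Then on the unit cube $g$ is the restriction of a
solution of \eqref{eq} in $n+m$ variables, where $m$ is an absolute
constant and $F$ is infinitely differentiable and uniformly elliptic.

Fix $\alpha\in(0,1)$.

\begin{assumption}\label{ass}
We are given a bounded domain $\Omega\subset\bR^{d}$ and a closed
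rectangular box $Q\subset\Omega$ of dimension $d-m$.
\end{assumption}

Our two main results follow. In both, $N_{0}$ is an absolute constant.

\begin{theorem}\label{th1}
Let $m\geq N_{0}\alpha^{-3}$. Then there exist $\delta\in(0,1]$ and
$\phi\in C^{\infty}(\bR^{d})$, depending only on $\alpha$, $\Omega$,
and $Q$, with the following property. For any $g$ with
$\|g\|_{C^{1,\alpha}(\bR^{d})}\leq1$ there is a $\delta$-elliptic
$F\in C^{\infty}(\bS)$ with $F(0)=0$ such that the problem
\begin{equation}\label{dir}
F(D^{2}u)=0\quad\text{in }\Omega,\qquad u=\phi\quad\text{on }\partial\Omega
\end{equation}
has a viscosity solution
$u\in C^{1}(\bar\Omega)\cap C^{\infty}(\bar\Omega\setminus Q)$
satisfying
$$
u=g\quad\text{on }Q.
$$
\end{theorem}

\begin{theorem}\label{th2}
Let $m\geq N_{0}\alpha^{-3/2}\sqrt d$. Then the assertion of Theorem
\ref{th1} holds with
$$
u=g\quad\text{and}\quad Du=Dg\quad\text{on }Q.
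$$
\end{theorem}

By the comparison principle (see \cite{CIL}), $u$ is the only
continuous viscosity solution of \eqref{dir}. So the behavior of $u$
on $Q$ is produced inside $\Omega$ by the operator, out of fixed
smooth boundary data. If we let $\phi$ be multiplied by a constant,
the bound on the norm of $g$ can be dropped. Together with the
interior $C^{1,\gamma}$ estimate this gives the following
characterization.

\begin{corollary}
Let $g$ be a function on a closed cube $Q\subset\bR^{n}$. It is the
restriction of a solution of some uniformly elliptic equation
\eqref{eq}, defined near $Q$ in some $\bR^{d}\supset\bR^{n}$, if and
only if $g\in C^{1,\alpha}(Q)$ for some $\alpha>0$.
\end{corollary}

\begin{example}
Any $v\in C^{\alpha}(\bR^{n})$ can be written as $g_{t}(\cdot,0)$
with $g(x,t)\in C^{1,\alpha}(\bR^{n+1})$. By Theorem \ref{th1}, on a
cube $v$ is the restriction of a first derivative of a solution of
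\eqref{eq}. In particular, this applies to solutions of linear
uniformly elliptic equations with measurable coefficients. In this
sense nothing is lost when one differentiates \eqref{eq} and regards
the result as such a linear equation.
\end{example}

\begin{example}
Let $\alpha=\log_{3}4-1$. By Whitney's extension theorem, the natural
parameter of the von Koch curve extends to a function
$g\in C^{1,\alpha}(\bR^{2})$ with $Dg=0$ on the curve (cf.~\cite{Wh}).
By Theorem \ref{th2}, in large dimensions there is a solution of a
smooth uniformly elliptic equation \eqref{eq} that is not constant on
an arc of its critical points. Thus Sard's theorem fails for solutions
of \eqref{eq}.
\end{example}

Two features of Theorem \ref{th1} cannot be removed. First, some
restriction on the codimension is necessary.

\begin{theorem}\label{th3}
Let $d\geq2$. There is a function $g$ on $\bR^{d-1}\subset\bR^{d}$
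that belongs to $C^{1,\alpha}$ for all $\alpha<1$ and is not the
restriction of any solution of any uniformly elliptic equation
\eqref{eq} in any neighborhood of the origin.
\end{theorem}

Second, the operator has to depend on $g$.

\begin{theorem}\label{th4}
Let $F$ be uniformly elliptic and $\dim Q\geq1$. Then the functions
that extend to solutions of \eqref{eq} near $Q$ form a set of the
first category in $C^{1,\alpha}(Q)$.
\end{theorem}

\begin{remark}
We do not determine the least codimension for which Theorem
\ref{th1} holds. In particular, we do not know whether it must grow
as $\alpha\downarrow0$. We also do not claim that $F$ can be taken
homogeneous or invariant under rotations.
\end{remark}

Let us compare these results with earlier work. Solutions of
\eqref{eq} are classical if $d=2$ (Nirenberg \cite{Ni}) or if $F$ is
convex or concave (Evans \cite{Ev}, Krylov \cite{Kr82}). Krylov
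\cite{Kr16} proved solvability in $W^{2}_{p}$, $p>d$, under a relaxed
convexity assumption imposed only for large $|D^{2}u|$. That paper
also asks how far one can go with no convexity, and it was our
starting point. If $DF$ is uniformly continuous, Armstrong,
Silvestre, and Smart \cite{ASS} showed that solutions are classical
outside a closed set of dimension less than $d$.

Nonclassical solutions were discovered by Nadirashvili and
Vl\u{a}du\c{t} \cite{NV07} for $d=12$. Examples for $d=5$ are given
in \cite{NTV} and \cite{NV13}, and the latter paper shows that
$\gamma$ can be arbitrarily small. Recently Kim \cite{Kim} found
examples for $d=4$. These solutions have one singular point, or a
singular subspace after dummy variables are added. The work closest
to ours is that of Chu \cite{Chu}. He prescribes the singular
\emph{set} of a $C^{1,1}$ solution in $\bR^{5}$, up to a countable
set, by adding localized copies of the solution from \cite{NTV} to a
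cubic polynomial. In all these examples the solution coincides with a
polynomial on its singular set. Here we prescribe the \emph{solution
itself} on the singular set, and we allow every function that the
known regularity theory allows. None of the above examples is used.

As in \cite{NV07}, we construct $u$ first and $F$ afterwards. This is
possible if the differences $D^{2}u(x)-D^{2}u(x')$ have positive and
negative eigenvalues comparable with their norm. We build one function
$U$, vanishing on $Q$, that has this property with a large margin.
For points at distance $\rho$ from $Q$ and at least $\rho$ from each
other, the margin is of order $\rho^{\alpha-1}$ or more. This leaves
room to add a regularization of any $C^{1,\alpha}$ function. A
solution that does not change along $Q$ has no margin at all. So $U$
has to oscillate along $Q$ at every scale, and its Hessian has to
record the position of the point.

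The function $U$ is a sum of strongly anisotropic layers. Each layer
stores a code of the point in mixed second derivatives within one
block of variables. The next two layers vary slowly in that block and
do not spoil the code. All other variables are refined rapidly, and
this makes the Hessian grow. Adding oscillations in successive
directions goes back to Nash \cite{Na}; for a recent use of
oscillatory constructions for linear nondivergence equations see
\cite{LST}. The code is a variant of the lacunary embeddings of
Assouad \cite{As}.

The code is constructed in Section \ref{s2} and the layers in Section
\ref{s3}. Section \ref{s4} contains the main estimate. Theorems
\ref{th1} and \ref{th2} are proved in Section \ref{s5}, and Theorems
\ref{th3} and \ref{th4} in Section \ref{s6}. The passage from a set
of matrices to an operator is described in the appendix, Section
\ref{s7}.

\section{A lacunary code}\label{s2}

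Set
$$
\beta=\alpha/4,\qquad M=\lceil3/\beta\rceil,\qquad
e(t)=\cos t+\sqrt{-1}\sin t .
$$
For $t,t'\in\bR$ and integers $n,l\geq0$ put
$$
\varphi_{n}=|e(2^{n}t)-e(2^{n}t')|,\qquad
\omega_{l}=\omega_{l}(t,t')=\sum_{n=0}^{l}2^{-\beta(l-n)}\varphi_{n}.
$$
Also define $\Lambda_{l,0}(t)=e(2^{l}t)$ and
$$
\Lambda_{l,\nu}(t)=\sum_{\substack{0\leq n\leq l\\ n\equiv\nu\ (\mathrm{mod}\ M)}}
2^{-\beta(l-n)}e(2^{n}t),\qquad \nu=1,\dots,M .
$$
What matters below is that the number of these functions does not
depend on $l$.

\begin{lemma}\label{code}
{\rm(i)} For integers $q\geq0$ we have
$2^{-\beta q}\omega_{l}\leq\omega_{l+q}\leq2^{q+1}\omega_{l}$.

{\rm(ii)} If $|t-t'|\leq1$, then
$\omega_{l}\geq2^{-\beta l-1}\min(1,2^{l}|t-t'|)$.

{\rm(iii)} There is a constant $C=C(\beta)$ such that, for $n=0,1,2$
and all $\nu$,
$$
2^{-ln}|\Lambda^{(n)}_{l,\nu}|\leq C,\qquad
2^{-ln}|\Lambda^{(n)}_{l,\nu}(t)-\Lambda^{(n)}_{l,\nu}(t')|\leq\omega_{l},
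$$
and
\begin{equation}\label{inj}
\omega_{l}\leq C\sum_{\nu=0}^{M}|\Lambda_{l,\nu}(t)-\Lambda_{l,\nu}(t')| .
\end{equation}
\end{lemma}

\begin{proof}
Note that
\begin{equation}\label{double}
\varphi_{n+1}=\varphi_{n}\sqrt{4-\varphi_{n}^{2}} .
\end{equation}
Hence $\varphi_{l+n}\leq2^{n}\varphi_{l}\leq2^{n}\omega_{l}$, and (i)
follows.

For (ii), take the largest $n\leq l$ with $2^{n}|t-t'|\leq2$. Then
$$
\varphi_{n}\geq2^{n-1}|t-t'|\geq\tfrac12\min(1,2^{l}|t-t'|).
$$

The first two estimates in (iii) follow by differentiating term by
term. To prove \eqref{inj}, observe that by \eqref{double}
$\varphi_{n}\leq1$ implies $\varphi_{n}\leq\varphi_{n+1}$. If
$\varphi_{n}\leq1$ for all $n\leq l$, then
$\omega_{l}\leq C\varphi_{l}$ and we are done. Otherwise let $n_{0}$
be the largest $n\leq l$ with $\varphi_{n}>1$. Then
$\varphi_{n}\leq\varphi_{l}$ for $n_{0}<n\leq l$, so that
$$
\omega_{l}\leq C\varphi_{l}+C2^{-\beta(l-n_{0})}.
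$$
Take $\nu\in\{1,\dots,M\}$ with $\nu\equiv n_{0}$ (mod $M$). Since
$2^{-\beta M}\leq1/8$,
$$
|\Lambda_{l,\nu}(t)-\Lambda_{l,\nu}(t')|\geq
2^{-\beta(l-n_{0})}\Big(1-2\sum_{n\geq1}8^{-n}\Big)-C\varphi_{l}
\geq\tfrac12\,2^{-\beta(l-n_{0})}-C\varphi_{l}.
$$
As $\varphi_{l}=|\Lambda_{l,0}(t)-\Lambda_{l,0}(t')|$, this gives
\eqref{inj}.
\end{proof}

\section{The layers}\label{s3}

After a rigid motion and a dilation, we may suppose in Sections
\ref{s3}--\ref{s5} that
$$
\bar\Omega\subset G:=(-1/2,1/2)^{d},\qquad Q=\prod_{i=1}^{d}[-R_{i},R_{i}],
$$
where $m$ of the numbers $R_{i}$ vanish. Set
$J=\lceil16/\alpha\rceil\geq17$. We treat two cases at once.

\emph{Case A} (for Theorem \ref{th1}). Put $k=16J(2M+3)$ and assume
that $m\geq2Jk+16J^{2}$.

\emph{Case B} (for Theorem \ref{th2}). Let $k$ be the least positive
integer with $k(k-1)\geq2(2M+3)d$ and assume that $m\geq2Jk$.

Since $J$ and $M$ are of order $1/\alpha$, these assumptions follow
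from those of the theorems if $N_{0}$ is large enough.

Choose $2Jk$ indices $i$ with $R_{i}=0$ and call them \emph{normal}.
Call the other indices \emph{tangential}. Split $\{1,\dots,d\}$ into
$2J$ \emph{groups}, each containing $k$ normal indices. In Case A we
also require that each group contain at least
$$
p:=\lfloor(d-2Jk)/(2J)\rfloor\geq8J
$$
tangential indices. Join the groups in pairs into $J$ \emph{blocks},
numbered by the residues modulo $J$. By block $j$ we mean the block
whose number is the residue of $j$.

\subsection*{Scales}
Let $r=2^{-q}$, where the integer $q\geq3$ will be chosen later. For
an index $i$ in block $a$ put $s_{0i}=1$ and
$$
s_{j+1,i}=\begin{cases}s_{ji}/2&\text{if } j\equiv a\text{ or }j\equiv a+1
\pmod J,\\ rs_{ji}&\text{otherwise.}\end{cases}
$$
In the first case we say that the step from $j$ to $j+1$ is
\emph{slow} for block $a$.

Throughout Sections \ref{s3}--\ref{s5}, the letters $C$ and $c$ denote
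positive constants depending only on $\alpha$, $d$, and $Q$. In
particular, they are independent of $j$ and $r$. Constants denoted by
$N$ may also depend on $\Omega$, on $r$, and on the parameter
$\varepsilon$ introduced in Section \ref{s4}, but not on $j$.

Put $\sigma=(r^{J-2}/4)^{1/J}$. The ratio $s_{ji}/\sigma^{j}$ is
periodic in $j$, so
\begin{equation}\label{iso}
N^{-1}\sigma^{j}\leq s_{ji}\leq N\sigma^{j},\qquad
r\leq\sigma\leq r^{1-2/J}\leq1/2 .
\end{equation}
At most $j/8+2$ of the first $j$ steps are slow for a given block.
Hence $s_{ji}\leq2^{4-2j}$, and since $\beta\leq1/4$,
\begin{equation}\label{small}
2^{j}s_{ji}\leq8s_{ji}^{\beta}.
\end{equation}

For each tangential $i$ fix a smooth function
$\psi_{i}:\bR\to[0,1/2]$ with bounded derivatives that vanishes
exactly on $[-R_{i},R_{i}]$. Define
$$
\eta_{ji}(x)=x_{i}/s_{ji}\quad\text{for normal }i,\qquad
\eta_{ji}(x)=2^{j}\psi_{i}(x_{i})\quad\text{for tangential }i,
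$$
$$
G_{j}=\{x\in G:|\eta_{ji}(x)|\leq1/2\text{ for all }i\}.
$$
Each $\eta_{j+1,i}$ equals $\eta_{ji}$ times $2$ or $1/r$. The sets
$G_{j}$ decrease, $G_{0}=G$, and $\bigcap_{j}G_{j}=Q$.

Write $s_{ji}=2^{-l(j,i)}$, and for $x,x'\in G$ put
$$
d_{j}=d_{j}(x,x')=\sum_{i=1}^{d}|\eta_{ji}(x)-\eta_{ji}(x')|
+\sum_{i\text{ tangential}}\omega_{l(j,i)}(x_{i},x_{i}').
$$
Lemma \ref{code} (i), (ii) and \eqref{iso} give
\begin{equation}\label{dcomp}
r^{\beta}d_{j}\leq d_{j+1}\leq(2/r)\,d_{j},
\end{equation}
\begin{equation}\label{dlow}
d_{j}\geq N^{-1}\sigma^{j\beta}\min(1,\sigma^{-j}|x-x'|).
\end{equation}

\subsection*{Labels}
Fix $j\geq0$. The \emph{labels} of the variable $x_{i}$ are the
following functions of $x_{i}$ alone: $2+\eta_{ji}$ and, if $i$ is
tangential, also
$$
C_{1}+\operatorname{Re}\Lambda_{l(j,i),\nu}(x_{i}),\qquad
C_{1}+\operatorname{Im}\Lambda_{l(j,i),\nu}(x_{i}),\qquad\nu=0,\dots,M .
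$$
We take $C_{1}=C_{1}(\beta)$ so large that all labels are at least $1$
on $G_{j}$. By \eqref{inj}, for any $x,x'\in G$ there is a label
$\ell$ such that
\begin{equation}\label{label}
|\ell(x)-\ell(x')|\geq c\,d_{j}(x,x').
\end{equation}
The total number of labels is $L=2Jk+(2M+3)(d-2Jk)$.

Let $\Gamma$ be one of the two groups of block $j$. In Case A, select
$p$ tangential indices $i$ in $\Gamma$, split the normal indices of
$\Gamma$ into $k/2$ disjoint pairs $(\mu,\nu)$, and set
$$
\Pi_{\Gamma}=\sum_{i}\sum_{(\mu,\nu)}\ell_{i\mu\nu}
\big[\eta_{j\mu}\sin(x_{i}/s_{ji})-\eta_{j\nu}\cos(x_{i}/s_{ji})\big].
$$
In Case B set
$$
\Pi_{\Gamma}=\sum_{\mu<\nu}\ell_{\mu\nu}\,\eta_{j\mu}\eta_{j\nu},
$$
where $\mu$ and $\nu$ run through the normal indices of $\Gamma$.

In both cases the coefficients $\ell_{i\mu\nu}$ or $\ell_{\mu\nu}$ are
chosen as follows. Every label of every variable \emph{not in}
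$\Gamma$ is used once, and the remaining coefficients equal $1$. There
are enough places for this. In Case A we have $d-2Jk\leq4Jp$, so
$L\leq pk/4+pk/4=pk/2$. In Case B we have
$L\leq(2M+3)d\leq k(k-1)/2$.

Take $\chi\in C_{0}^{\infty}(-1,1)$ with $\chi=1$ on $[-1/2,1/2]$. If
$\Gamma$ and $\Gamma'$ are the two groups of block $j$, define the
$j$th \emph{layer} $V_{j}$ and its normalized Hessian $H_{j}$ by
$$
V_{j}=(\Pi_{\Gamma}+\Pi_{\Gamma'})\prod_{i=1}^{d}\chi(\eta_{ji}),\qquad
H_{j}=\big(s_{ji}s_{ji'}D_{ii'}V_{j}\big)_{i,i'=1}^{d}.
$$
We have $V_{j}=0$ on $Q$, and in Case B also $DV_{j}=0$ on $Q$.
Furthermore,
\begin{equation}\label{supp}
V_{n}\text{ vanishes near every point of }G\setminus G_{j}
\text{ if }n\geq j+1 .
\end{equation}

\begin{lemma}\label{upper}
There is a constant $C_{0}$, independent of $j$ and $r$, such that for
all $x,x'\in G$ and all $i$
$$
|V_{j}(x)|+s_{ji}|D_{i}V_{j}(x)|+|H_{j}(x)|\leq C_{0},
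$$
$$
|H_{j}(x)-H_{j}(x')|\leq C_{0}\min(1,d_{j}(x,x')).
$$
\end{lemma}

\begin{proof}
The function $V_{j}$ and its normalized derivatives of order at most
two are linear combinations of at most $C$ products, with coefficients
bounded by $C$. Each product has at most $C$ factors of the following
three kinds:

(a) $\chi^{(n)}(\eta_{ji})\,\eta_{ji}^{n'}$ with $n,n'\leq2$;

(b) real or imaginary parts of
$s_{ji}^{n}\Lambda^{(n)}_{l(j,i),\nu}(x_{i})$ with $n\leq2$ and
tangential $i$ (these include the sine and cosine of $x_{i}/s_{ji}$);

(c) $2^{j}s_{ji}^{n}\psi_{i}^{(n)}(x_{i})$ with $n=1,2$ and tangential
$i$.

It suffices to check that each factor is bounded by $C$ and that its
increment is at most $Cd_{j}$. For (a) this holds because $\chi$ has
compact support. For (b) it is Lemma \ref{code} (iii). A factor of
kind (c) is bounded by \eqref{small}. By \eqref{small} and Lemma
\ref{code} (ii), its increment is at most
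$Cs_{ji}^{\beta}|x_{i}-x_{i}'|\leq C\omega_{l(j,i)}(x_{i},x_{i}')$.
\end{proof}

For a symmetric matrix $X$ set
$$
\lambda(X)=\min\big(\lambda_{\max}(X),-\lambda_{\min}(X)\big).
$$
Then $|\lambda(X)-\lambda(Y)|\leq|X-Y|$, and
$\lambda(X)\geq\lambda(X')$ for any principal submatrix $X'$ of $X$.
By $X|_{j}$ we denote the principal submatrix corresponding to block
$j$.

\begin{lemma}\label{lower}
There is a constant $c_{0}>0$, independent of $j$ and $r$, such that
for all $x,x'\in G_{j}$
$$
\lambda\big((H_{j}(x)-H_{j}(x'))|_{j}\big)\geq c_{0}d_{j}(x,x'),\qquad
\lambda\big(H_{j}(x)|_{j}\big)\geq c_{0}.
$$
\end{lemma}

\begin{proof}
On $G_{j}$ the product of cut-off functions equals $1$ and its
derivatives vanish. Each term of $\Pi_{\Gamma'}$ depends on at most
one variable of $\Gamma$, namely through its label. If that variable
is normal, the dependence is affine. The coefficients of
$\Pi_{\Gamma}$ do not depend on the variables of $\Gamma$ at all.
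Therefore on $G_{j}$ we have
\begin{equation}\label{diag}
(H_{j})_{\mu\mu}=0\quad\text{for all normal }\mu\in\Gamma,
\end{equation}
and
$$
(H_{j})_{i\mu}+\sqrt{-1}\,(H_{j})_{i\nu}=\ell_{i\mu\nu}\,e(x_{i}/s_{ji})
\quad\text{in Case A},
$$
$$
(H_{j})_{\mu\nu}=\ell_{\mu\nu}\quad\text{in Case B}.
$$
The same is true with $\Gamma$ and $\Gamma'$ interchanged.

Let $X=H_{j}(x)-H_{j}(x')$, where $x\neq x'$, and take the label
$\ell$ from \eqref{label}. Its variable lies outside at least one of
the two groups, say outside $\Gamma$. Then $\ell$ is a coefficient of
$\Pi_{\Gamma}$. Since labels are positive on $G_{j}$,
$$
|\ell(x)e(t)-\ell(x')e(t')|\geq|\ell(x)-\ell(x')|\quad\text{for all }t,t'.
$$
So in both cases there are a normal $\mu\in\Gamma$ and another index
$i\in\Gamma$ with $|X_{i\mu}|\geq cd_{j}$. By \eqref{diag}, the
corresponding $2\times2$ principal submatrix of $X$ has determinant
$-X_{i\mu}^{2}\leq-c^{2}d_{j}^{2}$. By Lemma \ref{upper}, its
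eigenvalues do not exceed $C_{0}d_{j}$ in magnitude. Hence they have
opposite signs and are at least $(c^{2}/C_{0})d_{j}$ in magnitude.

For $X=H_{j}(x)$ we argue in the same way with $1$ in place of
$d_{j}$, using that every coefficient of $\Pi_{\Gamma}$ is at least
$1$ on $G_{j}$.
\end{proof}

\section{The main estimate}\label{s4}

Set $\rho(x)=\dist(x,Q)$, and for $x,x'\in G\setminus Q$ set
$$
\varrho=\min(\rho(x),\rho(x')),\qquad
T(x,x')=\varrho^{\alpha-1}\min\big(1,|x-x'|/\varrho\big).
$$

\begin{theorem}\label{carrier}
There exist a function $U\in C^{1}(G)\cap C^{\infty}(G\setminus Q)$
and a constant $N_{1}\geq1$ such that $U=0$ on $Q$, in Case B also
$DU=0$ on $Q$, and for all $x,x'\in G\setminus Q$
\begin{equation}\label{main1}
N_{1}\lambda\big(D^{2}U(x)-D^{2}U(x')\big)\geq
|D^{2}U(x)-D^{2}U(x')|+T(x,x'),
\end{equation}
\begin{equation}\label{main2}
N_{1}\lambda\big(D^{2}U(x)\big)\geq|D^{2}U(x)|+\rho(x)^{\alpha-1}.
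\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1. Definition of $U$.} The constants $C_{0}$ and $c_{0}$ in
Lemmas \ref{upper} and \ref{lower} do not depend on $r$. So we can
choose first $\varepsilon\in(0,1)$ and then $r$ so small that
\begin{equation}\label{choice}
8\varepsilon+(8\varepsilon)^{2}+\sum_{t=1}^{\infty}(r^{1/2}/\varepsilon)^{t}
\leq\frac{c_{0}}{2C_{0}},\qquad r^{\alpha/2}\leq\varepsilon .
\end{equation}
Define
$$
U=\sum_{j=0}^{\infty}(\varepsilon r)^{j}V_{j}.
$$
By Lemma \ref{upper} and \eqref{iso}, the $C^{1}$ norm of the $j$th
term is at most $N(\varepsilon r/\sigma)^{j}\leq N\varepsilon^{j}$.
Thus $U\in C^{1}(G)$, and $U$ vanishes on $Q$ as claimed. By
\eqref{supp} the sum is locally finite in $G\setminus Q$, so $U$ is
smooth there.

\emph{Step 2. Choice of a block.} For $x\in G\setminus Q$ let $n(x)$
be the largest $n$ with $x\in G_{n}$. Some $|\eta_{n(x)+1,i}(x)|$
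exceeds $1/2$. Since the $\psi_{i}$ are Lipschitz continuous and
$\sigma\leq1/2$, it follows that
\begin{equation}\label{dist}
\rho(x)\geq N^{-1}\sigma^{n(x)}.
\end{equation}
Take $x,x'\in G\setminus Q$. By symmetry we may assume that
$n(x)\geq n(x')$. Put
$$
X=D^{2}U(x)-D^{2}U(x'),\qquad X_{n}=H_{n}(x)-H_{n}(x').
$$
We define an integer $j$ and a number $h$ according to two
possibilities.

If $n(x)\leq n(x')+1$, let $j=n(x')$ and $h=d_{j}(x,x')$. Then
$x,x'\in G_{j}$.

If $n(x)\geq n(x')+2$, let $j=n(x)$ and $h=1$. Then $x\in G_{j}$ and,
by \eqref{supp}, $H_{j}(x')=0$.

In either case neither point is in $G_{j+2}$. From \eqref{supp},
Lemmas \ref{upper} and \ref{lower}, and \eqref{dcomp} we get
\begin{equation}\label{facts1}
\lambda(X_{j}|_{j})\geq c_{0}h,\qquad X_{n}=0\quad\text{for }n\geq j+3,
\end{equation}
\begin{equation}\label{facts2}
|X_{j+t}|\leq C_{0}(2/r)^{t}h\quad(t=0,1,2),\qquad
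|X_{j-t}|\leq C_{0}r^{-\beta t}h\quad(1\leq t\leq j).
\end{equation}

\emph{Step 3. The $j$th layer dominates in block $j$.} Take any $i$ in
block $j$ and set $w_{n}=(\varepsilon r)^{n}s_{ni}^{-2}$. All indices
of a block have the same scales, so
$$
X|_{j}=\sum_{n=0}^{j+2}w_{n}X_{n}|_{j}.
$$
The ratio $w_{n+1}/w_{n}$ equals $4\varepsilon r$ if the step from $n$
to $n+1$ is slow for block $j$, and equals $\varepsilon/r$ otherwise.
The two steps following $j$ are slow, whence
$$
w_{j+t}=(4\varepsilon r)^{t}w_{j},\qquad t=1,2 .
$$
The step from $j-t'$ to $j-t'+1$ is slow only if $t'\equiv0$ or
$t'\equiv-1$ (mod $J$). So among the $t$ steps preceding $j$, at most
$2t/(J-1)\leq t/8$ are slow, whence
$$
w_{j-t}\leq\varepsilon^{-t}r^{3t/4}w_{j},\qquad1\leq t\leq j .
$$
Combining this with \eqref{facts2}, \eqref{choice}, and
$\beta\leq1/4$, we find
$$
\sum_{n\neq j}w_{n}|X_{n}|\leq\tfrac12c_{0}w_{j}h .
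$$
Now \eqref{facts1} yields
\begin{equation}\label{est1}
\lambda(X)\geq\lambda(X|_{j})\geq\tfrac12c_{0}w_{j}h .
\end{equation}
On the other hand, by \eqref{iso} all scales $s_{n1},\dots,s_{nd}$ are
comparable with constant $N$. Therefore
\begin{equation}\label{est2}
|X|\leq N\sum_{n}w_{n}|X_{n}|\leq Nw_{j}h .
\end{equation}

\emph{Step 4. The margin.} Since $J\geq16/\alpha$,
$$
(1-2/J)(1+\alpha-\beta)\geq1+3\alpha/4-4/J\geq1+\alpha/2 .
$$
Hence, by \eqref{iso} and \eqref{choice},
$\sigma^{1+\alpha-\beta}\leq r^{1+\alpha/2}\leq\varepsilon r$, and
\begin{equation}\label{wj}
w_{j}\geq N^{-1}(\varepsilon r)^{j}\sigma^{-2j}\geq
N^{-1}\sigma^{j(\alpha-1-\beta)} .
\end{equation}
By \eqref{dlow}, for both choices of $h$ we obtain
$$
w_{j}h\geq N^{-1}\sigma^{j(\alpha-1)}\min(1,\sigma^{-j}|x-x'|).
$$
Finally, $\varrho\geq N^{-1}\sigma^{j}$ by \eqref{dist}, and the
expression defining $T$ is decreasing in $\varrho$. Thus
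$w_{j}h\geq N^{-1}T(x,x')$. Together with \eqref{est1} and
\eqref{est2} this proves \eqref{main1}.

To prove \eqref{main2}, take $j=n(x)$, $h=1$, $X=D^{2}U(x)$, and
$X_{n}=H_{n}(x)$. Then \eqref{facts1} and \eqref{facts2} hold again,
and so do \eqref{est1} and \eqref{est2}. It remains to note that
$w_{j}\geq N^{-1}\rho(x)^{\alpha-1}$ by \eqref{wj} and \eqref{dist}.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{s5}

\emph{Step 1. Regularization of $g$.} Let $\rho_{*}$ be a regularized
distance to $Q$ (see \cite[Chapter VI]{St}). It is smooth outside $Q$,
is comparable with $\rho$, and satisfies
$|D^{n}\rho_{*}|\leq N\rho^{1-n}$ for $n\leq3$. Take an even
$\zeta\in C_{0}^{\infty}(\bR^{d})$ with unit integral and set
$$
\tilde g(x)=\int g(x+\rho_{*}(x)y)\zeta(y)\,dy .
$$
For $x\notin Q$ this equals
$\rho_{*}^{-d}(x)\int g(y)\zeta((y-x)/\rho_{*}(x))\,dy$. The operation
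$g\mapsto\tilde g$ preserves affine functions. Subtracting from $g$
its first-order Taylor polynomial at $x$ and differentiating the
kernel, we see that in $G\setminus Q$
$$
|\tilde g-g|\leq N\rho^{1+\alpha},\qquad|D\tilde g-Dg|\leq N\rho^{\alpha},
$$
$$
|D^{2}\tilde g|\leq N\rho^{\alpha-1},\qquad|D^{3}\tilde g|\leq N\rho^{\alpha-2}.
$$
Multiply $\tilde g$ by a fixed function from $C_{0}^{\infty}(\Omega)$
that equals $1$ near $Q$, and call the product $\hat g$. Then
$\hat g\in C^{1}(G)\cap C^{\infty}(G\setminus Q)$, and $\hat g=g$,
$D\hat g=Dg$ on $Q$. The above bounds on the second and third
derivatives hold for $\hat g$ too. Use the bound on $D^{3}\hat g$ if
$|x-x'|\leq\varrho/2$ and the bound on $D^{2}\hat g$ otherwise. This
gives
\begin{equation}\label{ghat}
|D^{2}\hat g(x)-D^{2}\hat g(x')|\leq N_{2}T(x,x'),\qquad
|D^{2}\hat g(x)|\leq N_{2}\rho(x)^{\alpha-1},
\end{equation}
where $N_{2}\geq1$ is independent of $g$.

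\emph{Step 2. The function $u$.} With $U$ from Theorem \ref{carrier},
set
$$
K=2N_{1}N_{2},\qquad u=KU+\hat g .
$$
Then $u=g$ on $Q$, and in Case B also $Du=Dg$ on $Q$. Near
$\partial\Omega$ we have $u=KU$. So we can take for $\phi$ any smooth
function that equals $KU$ near $\partial\Omega$, and it does not
depend on $g$.

Let $x,x'\in G\setminus Q$, and put $X=D^{2}U(x)-D^{2}U(x')$ and
$Y=D^{2}u(x)-D^{2}u(x')$. By \eqref{main1} and \eqref{ghat},
$$
\lambda(Y)\geq N_{2}\big(|X|+T(x,x')\big),\qquad
|Y|\leq K\big(|X|+T(x,x')\big).
$$
Hence
\begin{equation}\label{u1}
\lambda(Y)\geq\frac{|Y|}{2N_{1}},\qquad|Y|\geq T(x,x')\geq N^{-1}|x-x'| .
\end{equation}
In the same way, \eqref{main2} gives
\begin{equation}\label{u2}
\lambda(D^{2}u(x))\geq\frac{|D^{2}u(x)|}{2N_{1}},\qquad
|D^{2}u(x)|\geq\rho(x)^{\alpha-1}.
\end{equation}

\emph{Step 3. The operator.} Set
$$
\cM=\{0\}\cup D^{2}u(G\setminus Q),\qquad
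\cK=\{0\}\cup D^{2}u(\bar\Omega\setminus Q).
$$
By \eqref{u1}, the smooth map $D^{2}u$ on $G\setminus Q$ has a
Lipschitz continuous inverse, so it is an embedding. By \eqref{u2},
the point $0$ is isolated in $\cM$ and $\cK$ is closed in $\bS$. By
\eqref{u1} and \eqref{u2}, Lemma \ref{ext} applies with
$\theta=1/(2N_{1})$. It provides a $\delta$-elliptic
$F\in C^{\infty}(\bS)$ vanishing on $\cK$, with $\delta$ independent
of $g$. Thus $F(0)=0$, and $F(D^{2}u)=0$ classically in
$\Omega\setminus Q$.

\emph{Step 4. The equation on $Q$.} We use a standard argument for
$C^{1}$ functions. Let $\mu$ be a normal index, so that
$Q\subset\{x_{\mu}=0\}$. Suppose that $\xi$ is smooth and $u-\xi$ has
a strict local maximum at $x_{0}\in Q$. For small $t>0$ the function
$u-\xi+t|x_{\mu}|$ has a local maximum at a point $x^{t}$, and
$x^{t}\to x_{0}$ as $t\downarrow0$. Since $u-\xi\in C^{1}$, this point
cannot lie on the hyperplane $\{x_{\mu}=0\}$. Hence
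$D^{2}u(x^{t})\leq D^{2}\xi(x^{t})$ and $F(D^{2}\xi(x^{t}))\geq0$.
Letting $t\downarrow0$ we get $F(D^{2}\xi(x_{0}))\geq0$. Local minima
are treated by using $-t|x_{\mu}|$. So $u$ is a viscosity solution in
$\Omega$, and both theorems follow. \qed

\section{Proof of Theorems \ref{th3} and \ref{th4}}\label{s6}

Let $B_{R}(x)$ be the open ball with center $x$ and radius $R$, let
$B_{R}=B_{R}(0)$, and let $B_{1}^{+}=B_{1}\cap\{x_{d}>0\}$. We use two
known facts about a $\delta$-elliptic $F$. In both, $N$ and $\gamma>0$
depend only on $d$ and $\delta$.

First, a solution of \eqref{eq} in $B_{1}$ satisfies
\begin{equation}\label{int}
\|u\|_{C^{1,\gamma}(B_{1/2})}\leq N\big(\sup|u|+|F(0)|\big),
\end{equation}
and the difference $w$ of two such solutions satisfies
$\|w\|_{C^{\gamma}(B_{1/2})}\leq N\sup|w|$. See \cite[Corollary 5.7,
Theorem 5.3, Proposition 4.10]{CC}.

Second, let $u$ be a solution in $B_{1}^{+}$ that is continuous up to
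the boundary and vanishes on $\{x_{d}=0\}$. Then, by Silvestre and
Sirakov \cite[Theorem 1.2]{SS}, there is $b\in\bR$ such that
\begin{equation}\label{bdry}
|u(x)-bx_{d}|\leq N\big(\sup|u|+|F(0)|\big)|x|^{2}\quad\text{in }B_{1}^{+}.
\end{equation}

\medskip\noindent
{\bf Proof of Theorem \ref{th3}.} Take
$\psi\in C_{0}^{\infty}(\bR^{d-1})$, supported in the open unit ball,
with $0\leq\psi\leq1$ and $\psi(0)=1$. For $n\geq1$ put
$$
z_{n}=4^{-n}e_{1},\quad R_{n}=4^{-n}/2,\quad
\tau_{n}=\exp(-100^{n}),\quad a_{n}=100^{n}\tau_{n}^{2},
$$
$$
g(x)=\sum_{n}a_{n}\psi\big((x-z_{n})/\tau_{n}\big),\qquad x\in\bR^{d-1}.
$$
The series converges in $C^{1,\alpha}$ for every $\alpha<1$. The balls
$B_{R_{n}}(z_{n})$ are disjoint, and $0\leq g\leq a_{n}$ for
$|x-z_{n}|\leq R_{n}$. We extend $g$ to $\bR^{d}$ as a function
independent of $x_{d}$.

Suppose that $u$ solves a uniformly elliptic equation \eqref{eq} near
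the origin and $u=g$ on $\{x_{d}=0\}$. Below $n$ is large and the
constants $N$ are independent of $n$.

In each half of $B_{R_{n}}(z_{n})$, where $\pm x_{d}>0$, let $u^{\pm}$
be the solution of \eqref{eq} with boundary values $u-g$ (see
\cite{CIL}). It vanishes on the flat part of the boundary. By
comparison, $0\leq u-u^{\pm}\leq a_{n}$. By \eqref{bdry} and scaling,
$$
|u^{\pm}(x)-b^{\pm}x_{d}|\leq NR_{n}^{-2}|x-z_{n}|^{2}
$$
for some numbers $b^{\pm}$. Put $r_{n}=R_{n}\sqrt{a_{n}}$ and
$$
v(x)=a_{n}^{-1}\big[u(z_{n}+r_{n}x)-\tfrac12(b^{+}+b^{-})r_{n}x_{d}\big],
\qquad x\in B_{1}.
$$
Then, for some number $\kappa$,
\begin{equation}\label{kink}
\big|v(x)-\kappa|x_{d}|\big|\leq N\quad\text{in }B_{1}.
\end{equation}
The function $v$ solves \eqref{eq} with the operator
$R_{n}^{2}F(R_{n}^{-2}X)$, which has the same ellipticity constant as
$F$. So \eqref{int} gives
$\|v\|_{C^{1,\gamma}(B_{1/2})}\leq N(|\kappa|+1)$. Using this and
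\eqref{kink}, we find for $t\in(0,1/2)$ that
$$
2|\kappa|t-N\leq|v(te_{d})+v(-te_{d})-2v(0)|\leq N(|\kappa|+1)t^{1+\gamma}.
$$
Fixing $t$ small enough we obtain $|\kappa|\leq N$. Hence $|Dv|\leq N$
in $B_{1/2}$. However,
$$
v(0)-v\big((\tau_{n}/r_{n})e_{1}\big)=1,\qquad
\tau_{n}/r_{n}=2(2/5)^{n}\to0 ,
$$
which is a contradiction. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{th4}.} We use a counting argument in the
spirit of \cite{CM}. For an integer $R\geq1$, let $S_{R}$ be the set
of solutions in $\{\rho<1/R\}$ that are bounded by $R$, where
$\rho=\dist(\cdot,Q)$. It suffices to show that their restrictions to
$Q$ form a nowhere dense subset of $C^{1,\alpha}(Q)$.

Fix $n\geq1$ and set
$$
O_{i}=\{\rho<R^{-1}(1-i/(n+1))\},\qquad i=0,\dots,n .
$$
Suppose that $i<n$ and that a subset of $S_{R}$ has diameter at most
$\eta$ in the uniform norm on $O_{i}$. The difference $w$ of any two
of its elements satisfies
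$$
|w(x)-w(x')|\leq N\eta(n|x-x'|)^{\gamma}\quad\text{in }O_{i+1},
$$
with $N$ independent of $n$ and $i$. So there is a set of at most
$Nn^{d}$ points in $O_{i+1}$ such that $|w|\leq\eta/4$ at these points
implies $|w|\leq\eta/2$ in $O_{i+1}$. Sorting the functions by their
values at these points, we split the subset into at most $4^{Nn^{d}}$
parts of diameter at most $\eta/2$ on $O_{i+1}$.

After $n$ steps we see that the restrictions of $S_{R}$ to $Q$ are
covered by $\exp(Nn^{d+1})$ sets of diameter at most $2^{1-n}R$ in
$C(Q)$. The same holds for the closure of this family.

On the other hand, take any ball in $C^{1,\alpha}(Q)$ and add disjoint
bumps of width $t$ to its center. For some $c>0$ and all small $t$,
this produces at least $2^{c/t}$ elements of the ball at mutual
distance at least $ct^{2}$ in $C(Q)$. Taking $ct^{2}=2^{2-n}R$ and
letting $n\to\infty$, we conclude that the closure contains no ball.
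\qed

\section{Appendix}\label{s7}

The following lemma is a version, for unbounded sets, of a
construction going back to Nadirashvili and Vl\u{a}du\c{t}
\cite{NV07}. Extension by an infimum, as in Step 2 below, is also used
in \cite{Chu} and \cite{Kim}.

\begin{lemma}\label{ext}
Let $\cM$ be a smooth embedded submanifold of $\bS$, whose components
may have different dimensions. Assume that, for some $\theta>0$,
$$
\lambda_{\max}(X-Y)\geq\theta|X-Y|\quad\text{for all }X,Y\in\cM .
$$
Let $\cK\subset\cM$ be nonempty and closed in $\bS$. Then there is a
$\delta$-elliptic $F\in C^{\infty}(\bS)$ that vanishes on $\cK$, where
$\delta$ depends only on $d$ and $\theta$.
\end{lemma}

\begin{proof}
Set $P_{\delta}(X)=\max_{a\in\bS_{\delta}}\tr aX$. There is
$\delta_{1}=\delta_{1}(d,\theta)\in(0,1]$ such that
\begin{equation}\label{pucci}
P_{\delta_{1}}(X-Y)\geq|X-Y|\quad\text{for all }X,Y\in\cM .
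\end{equation}

\emph{Step 1.} Take $X_{0}\in\cK$. By \eqref{pucci},
$P_{\delta_{1}}\geq0$ on the tangent space to $\cM$ at $X_{0}$. So the
orthogonal projection of the compact convex set $\bS_{\delta_{1}}$ on
this space contains the origin. In other words, some
$a\in\bS_{\delta_{1}}$ is orthogonal to this space.

Let $\pi$ be the nearest point projection on $\cM$, defined near
$X_{0}$. The function $\tr a(X-\pi(X))$ is smooth near $X_{0}$,
vanishes on $\cM$, and has gradient $a$ at $X_{0}$. Gluing such
functions by a partition of unity, we obtain a smooth function $F_{0}$
near $\cK$ such that $F_{0}=0$ and $DF_{0}\in\bS_{\delta_{1}/2}$ on
$\cK$. For each $X\in\cK$ choose $t(X)>0$ so that
$DF_{0}\in\bS_{\delta_{1}/3}$ in the ball with center $X$ and radius
$t(X)$.

\emph{Step 2.} For $\kappa\in(0,1/2)$ let $O$ be the union of the open
balls with centers $X\in\cK$ and radii $\kappa t(X)$. Write
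$P=P_{\delta_{1}/3}$. We claim that, if $\kappa$ is small enough,
\begin{equation}\label{two}
F_{0}(Y)-F_{0}(Y')\leq P(Y-Y')\quad\text{for all }Y,Y'\in O .
\end{equation}
Let $X$ and $X'$ be the centers corresponding to $Y$ and $Y'$, and let
$t=\max(t(X),t(X'))$. If $|X-X'|\leq t/2$, then $Y$ and $Y'$ lie in
one ball in which $DF_{0}\in\bS_{\delta_{1}/3}$, and \eqref{two}
follows. Otherwise the left side of \eqref{two} is at most $N\kappa t$,
while by \eqref{pucci} the right side is at least $t/2-N\kappa t$,
where $N=N(d,\delta_{1})$. This proves the claim.

Consequently, the function
$$
F_{1}(Y)=\inf_{Y'\in O}\big[F_{0}(Y')+P(Y-Y')\big]
$$
is finite on $\bS$ and equals $F_{0}$ on $O$. Since $P$ is
subadditive, $F_{1}(Y)-F_{1}(Y')\leq P(Y-Y')$ for all $Y,Y'\in\bS$.
Hence $F_{1}$ is $(\delta_{1}/3)$-elliptic (cf.~the appendix of
\cite{Kr16}).

\emph{Step 3.} Take a locally finite smooth partition of unity
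$\zeta_{0},\zeta_{1},\dots$ on $\bS$ such that $\zeta_{0}$ is
supported in $O$ and the other $\zeta_{n}$ have compact supports
disjoint from $\cK$. For $n\geq1$ let $F_{1,n}$ be a mollification of
$F_{1}$, and set
$$
F=\zeta_{0}F_{1}+\sum_{n\geq1}\zeta_{n}F_{1,n}.
$$
Then $F$ is smooth and vanishes on $\cK$. Its gradient is a convex
combination of elements of $\bS_{\delta_{1}/3}$ plus
$\sum_{n\geq1}(F_{1,n}-F_{1})D\zeta_{n}$. If the mollification radii
are small enough, the last sum is so small that
$DF\in\bS_{\delta_{1}/4}$ everywhere.
\end{proof}

\end{document}
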